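\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Mat}{\operatorname{Mat}}
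\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}

\title{Rosenberg's conjecture fails below the second negative
\texorpdfstring{\(K\)}{K}-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Rosenberg conjectured that negative algebraic \(K\)-theory
  is a homotopy functor on C*-algebras,
  and Aoki proved this for \(K_{-1}\), even for Banach rings.
  We disprove the conjecture in every degree \(\leq-3\).
  The CAR algebra is a counterexample in degree~\(-3\),
  and the \(c_0\)-sum of the matrix algebras is one
  in all even degrees \(\leq-4\).
  For Banach rings, invariance fails in every degree \(\leq-2\),
  so Aoki's range is exact.
  For C*-algebras, degree~\(-2\) remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Throughout, \(K\) denotes nonconnective algebraic \(K\)-theory,
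which sees only the underlying ring of a C*-algebra.
Rosenberg~\cite[Conjecture~2.2]{Rosenberg97}
(see also~\cite{Rosenberg90})
predicted that in nonpositive degrees
it nevertheless respects continuous homotopies:

\begin{conjecture}[Rosenberg]\label{conj}
  Let \(A\) be a real or complex C*-algebra and let \(j\leq0\).
  Then the inclusion of the constant functions induces an isomorphism
  \begin{equation}\label{e:const}
    K_j(A)\to K_j(\sC([0,1];A)).
  \end{equation}
\end{conjecture}

The map~\eqref{e:const} is split injective,
so only its surjectivity is in question.
The case \(j=0\) is classical.
For complex algebras the conjecture holds in all degrees
if \(A\) is commutative (Corti\~nas--Thom~\cite{CortinasThom12}),
stable (Karoubi~\cite{Karoubi79}, Suslin--Wodzicki~\cite{SuslinWodzicki92}),
or properly infinite (Corti\~nas--Phillips~\cite{CortinasPhillips}).
Real versions of the first two results are
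in~\cite{AokiCont} and~\cite{KaroubiWodzicki13}.
The strongest result without hypotheses on~\(A\)
is due to Aoki~\cite{AokiFirst}:
\eqref{e:const} is an isomorphism for \(j=-1\) and every Banach ring~\(A\).

We show that the conjecture is false:

\begin{Theorem}\label{main}
  There is a separable unital nuclear complex C*-algebra~\(A\)
  for which \eqref{e:const} fails to be surjective for every \(j\leq-3\).
\end{Theorem}

This algebra is assembled from three explicit ones.
Direct sums of C*-algebras are always \(c_0\)-sums.

\begin{Theorem}\label{examples}
  The map~\eqref{e:const} is not surjective in the following cases:
  \begin{enumerate}
    \item\label{i:three}
      \(j=-3\) and \(A\) is the CAR algebra \(\Mat_{2^\infty}(\CC)\).
      More generally, \(A\) can be any unital C*-algebra
      that has a tracial state and contains the CAR algebra unitally,
      e.g., any \(\mathrm{II}_1\)~factor.
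    \item\label{i:even}
      \(j\leq-4\) is even and \(A=\bigoplus_{d\geq1}\Mat_d(\CC)\).
    \item\label{i:odd}
      \(j\leq-5\) is odd and \(A=\bigoplus_{d\geq1}A_d\),
      where \(A_d\) is the separable homogeneous C*-algebra
      of Definition~\ref{ad}.
  \end{enumerate}
\end{Theorem}

\begin{remark}
  A complex C*-algebra is also a real one,
  so the real form of the conjecture fails too.
  So does the discreteness conjecture~\cite[Conjecture~7.1]{AokiSolid},
  since it implies Conjecture~\ref{conj}.
\end{remark}

The idea is as follows.
Conjecture~\ref{conj} in degree~\(j\) forces
every class in \(K_j(\sC_0((0,1);A))\) to come from \(K_{j+1}(A)\).
A class of the first kind is a loop,
and any number of loops can be concatenated
without increasing norms or sizes of matrices.
A class of the second kind is a solution of finitely many equations
in finitely many elements of~\(A\).
For \(A=\bigoplus_dA_d\),
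we concatenate more and more loops as \(d\) grows
and show that no finite system of equations can keep up.
This uses compactness in even degrees
and a Borsuk--Ulam theorem in odd degrees.
In degree~\(-3\) we instead construct a single loop
and show that it cannot come from~\(K_{-2}\), using the following:

\begin{Theorem}\label{vn}
  Every von Neumann algebra~\(M\) satisfies \(K_{-2}(M)=0\).
\end{Theorem}

In the generality considered by Aoki,
one more degree is lost:

\begin{Theorem}\label{banach}
  There is a commutative unital complex Banach algebra~\(A\)
  for which \eqref{e:const} fails to be surjective for every \(j\leq-2\).
\end{Theorem}

Together with~\cite{AokiFirst},
this says that, for \(j\leq0\),
the map \eqref{e:const} is an isomorphism for all Banach rings
if and only if \(j\geq-1\).

\begin{remark}
  For C*-algebras,
  Conjecture~\ref{conj} is now decided in every degree except~\(-2\).
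  We have not been able to settle that degree.
  Theorem~\ref{vn} does not decide it even for a von Neumann algebra~\(M\),
  since \(\sC([0,1];M)\) is not a von Neumann algebra.
\end{remark}

\begin{remark}
  We borrow several ideas.
  Approximating a function algebra by finitely generated rings
  is the method of~\cite{Rosenberg90,FriedlanderWalker01,CortinasThom12}.
  Using Euler classes to force finitely many matrix-valued functions
  to be diagonal somewhere goes back to Villadsen~\cite{Villadsen98}
  and Robert--R{\o}rdam~\cite{RobertRordam13}.
  Theorem~\ref{vn} uses a Calkin-type delooping,
  as in~\cite{Wagoner72,Drinfeld06,AokiFirst}.

  Theorem~\ref{banach} is a quick consequence of~\cite{CHWW13}
  and of the completion argument by which
  Aoki~\cite{AokiFirst} showed that lower \(K\)-groups
  do not commute with colimits of Banach algebras.
  The revised version of~\cite{AokiSolid},
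  which still lists Conjecture~\ref{conj} as open,
  refers to a counterexample in a part that we have not been able to consult.
  We therefore claim no priority for Theorem~\ref{banach}.
\end{remark}

\subsection*{Organization}

Section~\ref{s:rec} collects the results that we quote,
and Section~\ref{s:phi} introduces the invariant that detects our classes.

Section~\ref{s:sum} contains the main argument, which concerns direct sums.
We apply it to even degrees in Section~\ref{s:even}
and to odd degrees in Section~\ref{s:odd}.

We prove Theorem~\ref{vn} in Section~\ref{s:vn}.
In Section~\ref{s:three} we treat degree~\(-3\)
and finish the proofs of Theorems~\ref{main} and~\ref{examples}.
Section~\ref{s:ban}, on Theorem~\ref{banach},
is independent of the others.

\section{Recollection: \texorpdfstring{\(K\)}{K}-theory of C*-algebras}
\label{s:rec}

From now on, C*-algebras are complex and need not be unital,
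and homomorphisms between them preserve the involution.
We write \(\sK\) for the compact operators,
\(e_{ab}\) for matrix units,
\(\Mat_d\) for \(\Mat_d(\CC)\), and
\begin{equation*}
  CA=\sC_0((0,1];A),\qquad SA=\sC_0((0,1);A).
\end{equation*}

For a possibly nonunital ring~\(R\),
the spectrum \(K(R)\) is the fiber of \(K(R\rtimes\ZZ)\to K(\ZZ)\).
This functor commutes with filtered colimits.
In nonpositive degrees,
every ideal gives a long exact sequence~\cite[Chapter~XII]{Bass68}.
For C*-algebras more is true~\cite[Section~10]{SuslinWodzicki92}:

\begin{theorem}[Suslin--Wodzicki]\label{sw}
  The functor~\(K\) sends extensions of C*-algebras to fiber sequences.
  For a C*-algebra~\(A\),
  the groups \(K_*(A\otimes\sK)\) are naturally isomorphic
  to the topological \(K\)-groups of~\(A\).
\end{theorem}

We therefore put \(K^{\tp}(A)=K(A\otimes\sK)\).
The \emph{comparison map} \(K(A)\to K^{\tp}(A)\)
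is induced by \(a\mapsto a\otimes e_{11}\);
it is an equivalence when \(A\) is stable.
We freely use that \(K^{\tp}_*\) is homotopy invariant, stable,
\(2\)-periodic, and compatible with
inductive limits of C*-algebras~\cite{Blackadar98}.

Excision has the following formal consequences.
The corner inclusion \(A\to\Mat_d(A)\) induces an equivalence on~\(K\).
A finite sum of homomorphisms with orthogonal ranges
induces the sum of the induced maps.
Finally, the cokernel of~\eqref{e:const} is \(K_j(CA)\).
So our task is to find C*-algebras with \(K_j(CA)\neq0\).

We also need the commutative case of
the conjecture~\cite[Theorem~1.2]{CortinasThom12}:

\begin{theorem}[Corti\~nas--Thom]\label{ct}
  For \(j<0\), the functor \(Y\mapsto K_j(\sC(Y))\)
  on compact Hausdorff spaces is homotopy invariant.
  In particular, it vanishes on contractible spaces.
\end{theorem}

\section{The cofiber of the comparison map}\label{s:phi}

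\begin{definition}
  For a C*-algebra~\(A\),
  let \(\Phi(A)\) be the cofiber of \(K(A)\to K^{\tp}(A)\).
  Its homotopy groups fit into a natural exact sequence
  \begin{equation}\label{e:les}
    K_j(A)\to K_j^{\tp}(A)\to\Phi_j(A)\to K_{j-1}(A)\to K_{j-1}^{\tp}(A).
  \end{equation}
\end{definition}

The functor \(\Phi\) inherits excision,
invariance under corner inclusions \(A\to\Mat_d(A)\),
and additivity for orthogonal sums.
It vanishes on stable C*-algebras.
Since \(K^{\tp}(CA)=0\), we have
\begin{equation}\label{e:cone}
  \Phi_j(CA)\simeq K_{j-1}(CA).
\end{equation}
The negative \(K\)-groups of~\(\CC\) vanish,
so \(\Phi_j(\CC)\simeq K^{\tp}_j(\CC)\) for \(j<0\).
For even \(j<0\), we fix an identification of this group with~\(\ZZ\).
We write \(\partial\colon\Phi_j(A)\to\Phi_{j-1}(SA)\)
for the boundary map of \(SA\to CA\to A\).

\begin{lemma}\label{matricial}
  Let \(B=\sC_0(Y;\Mat_d)\) for a locally compact Hausdorff space~\(Y\),
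  and let \(j<0\).
  Then \(\partial\colon\Phi_j(B)\to\Phi_{j-1}(SB)\) is injective,
  and homotopic homomorphisms into~\(B\) induce the same map on~\(\Phi_j\).
\end{lemma}

\begin{proof}
  Both claims follow from \(\Phi_j(CB)=0\).
  By~\eqref{e:cone} and matrix invariance,
  this group is a summand of \(K_{j-1}(C\sC(Y^+))\),
  where \(Y^+\) is the one-point compactification.
  The latter group vanishes by Theorem~\ref{ct}.
\end{proof}

\begin{lemma}\label{local}
  Let \(Y\) be a compact Hausdorff space,
  \(j<0\), and \(\alpha\in\Phi_j(\sC(Y))\).
  If the value \(\alpha|_y\in\Phi_j(\CC)\) at a point~\(y\) is zero,
  then \(\alpha\) restricts to zero on a closed neighborhood of~\(y\).
  In general, the function \(y\mapsto\alpha|_y\) is locally constant.
\end{lemma}

\begin{proof}
  The image of \(\alpha\) in \(K_{j-1}(\sC(Y))\)
  comes from a finitely generated unital \(\CC\)-subalgebra \(R\subset\sC(Y)\).
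  This subalgebra determines a continuous map~\(f\)
  from \(Y\) to the space of complex points of \(\Spec R\).
  By the local conic structure of
  algebraic sets~\cite[Theorem~9.3.6]{BCR98},
  the point \(f(y)\) has a compact contractible neighborhood~\(L\).
  Put \(Y'=f^{-1}(L)\).
  The map \(R\to\sC(Y')\) factors through \(\sC(L)\),
  and \(K_{j-1}(\sC(L))=0\) by Theorem~\ref{ct}.
  Hence \(\alpha|_{Y'}\) comes from a class \(\alpha'\in K_j^{\tp}(\sC(Y'))\).
  If \(\alpha|_y=0\), then \(\alpha'|_y=0\).
  As \(K^{\tp}_j\) commutes with inductive limits,
  \(\alpha'\) then vanishes on a smaller closed neighborhood.
  For the last claim, subtract from \(\alpha\)
  the constant class with value \(\alpha|_y\).
\end{proof}

\section{Classes on direct sums}\label{s:sum}

Fix \(j<0\).
For \(x\in\Phi_j(\bigoplus_dA_d)\),
let \(x_d\in\Phi_j(A_d)\) denote its \(d\)th component.
We prove two statements about the sequences \((x_d)_d\) that can occur.
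The first says that there are few of them:

\begin{proposition}\label{few}
  There is a countable family of pairs \((U,u)\),
  where \(U\) is a C*-algebra with a chosen finite set of generators
  and \(u\in\Phi_j(U)\), with the following property.
  For any C*-algebras \(A_1,A_2,\dotsc\)
  and any \(x\in\Phi_j(\bigoplus_dA_d)\),
  there are a member \((U,u)\) and homomorphisms
  \(\phi_d\colon U\to A_d\), defined for large~\(d\), such that
  \begin{itemize}
    \item \(x_d=(\phi_d)_*u\) for all large~\(d\), and
    \item \(\lVert\phi_d(t)\rVert\to0\) for each chosen generator~\(t\).
  \end{itemize}
\end{proposition}

The second says that Conjecture~\ref{conj} would produce many.
For a C*-algebra~\(D\) and \(\sigma\in\Phi_j(D)\),
let \(\sigma_d\in\Phi_j(\Mat_d(D))\)
be the image of \(\sigma\) under the corner inclusion.

\begin{proposition}\label{many}
  Let \(\sigma\in\Phi_j(D)\).
  For each \(d\geq1\), suppose given
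  a locally compact Hausdorff space~\(Y_d\),
  a C*-subalgebra \(A_d\subset B_d=\sC_0(Y_d;\Mat_d)\),
  an integer \(N_d\geq1\), and homomorphisms
  \begin{equation*}
    \psi_{d,1},\dotsc,\psi_{d,N_d}\colon\Mat_d(D)\to A_d.
  \end{equation*}
  Put \(A=\bigoplus_dA_d\) and assume that \(K_{j-2}(CA)=0\).
  Then there is \(x\in\Phi_j(A)\) such that, for every~\(d\),
  \begin{equation*}
    x_d=\sum_{i=1}^{N_d}(\psi_{d,i})_*\sigma_d
    \quad\text{in }\Phi_j(B_d).
  \end{equation*}
\end{proposition}

The point is that the growth of \(N_d\) is unrestricted.

\begin{proof}[Proof of Proposition~\ref{few}]
  Consider pairs \((R,\xi)\),
  where \(R\) is a nonunital ring with a fixed finite presentation
  on generators \(t_1,\dotsc,t_m\), and \(\xi\in K_{j-1}(R)\).
  There are countably many presentations.
  Each \(K_{j-1}(R)\) is countable,
  being a summand of \(K_0\) of a Laurent polynomial ring over \(R\rtimes\ZZ\).
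  So there are countably many pairs.

  For \(\delta>0\), let \(U_\delta\) be the universal C*-algebra
  with a ring map \(R\to U_\delta\)
  such that \(\lVert t_l\rVert\leq\delta\) for all~\(l\).
  It exists because the relations have no constant terms,
  and it is generated by the~\(t_l\).
  The inductive limit of the \(U_\delta\) as \(\delta\to0\) is zero.
  We can therefore choose \(\delta\), depending only on \((R,\xi)\),
  such that \(\xi\) maps to zero in \(K^{\tp}_{j-1}(U_\delta)\).
  Put \(U=U_\delta\).
  By~\eqref{e:les}, the image of \(\xi\) in \(K_{j-1}(U)\)
  has a lift \(u\in\Phi_j(U)\), which we fix.
  This defines the family.

  Now let \(A=\bigoplus_dA_d\) and \(x\in\Phi_j(A)\).
  The ring \(A\) is a filtered colimit of finitely presented nonunital rings.
  So the image of \(x\) in \(K_{j-1}(A)\) is \(f_*\xi\)
  for some pair \((R,\xi)\) and ring map \(f=(f_d)_d\colon R\to A\).
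  Let \(\delta\) and \((U,u)\) be attached to this pair.
  We have \(\lVert f_d(t_l)\rVert\to0\).
  After discarding finitely many summands,
  all these norms are at most~\(\delta\),
  and \(f\) extends to a homomorphism \(\phi=(\phi_d)_d\colon U\to A\).
  The class \(x-\phi_*u\) maps to zero in \(K_{j-1}(A)\),
  so it comes from \(K_j^{\tp}(A)\).
  This group is the algebraic direct sum of the \(K_j^{\tp}(A_d)\).
  Hence only finitely many components of \(x-\phi_*u\) are nonzero.
\end{proof}

For the other proposition, we first treat the case of a single summand,
where no hypothesis is needed:

\begin{lemma}\label{corner}
  For every \(\sigma\in\Phi_j(D)\),
  there is \(s\in\Phi_j(\bigoplus_d\Mat_d(D))\)
  with \(s_d=\sigma_d\) for all~\(d\).
\end{lemma}

\begin{proof}
  Let \(E\) be the C*-algebra of sequences \((a_d)_d\)
  with \(a_d\in\Mat_d(D)\) that converge in \(D\otimes\sK\).
  Taking the limit gives an extension
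  \begin{equation*}
    0\to\bigoplus_d\Mat_d(D)\to E\to D\otimes\sK\to0.
  \end{equation*}
  Since \(\Phi(D\otimes\sK)=0\),
  the inclusion of the ideal is a \(\Phi\)-equivalence.
  Let \(s\) correspond to the image of \(\sigma\) under
  the homomorphism \(D\to E\), \(a\mapsto(a\otimes e_{11})_d\).
  The projections to \(\Mat_d(D)\) are defined on all of~\(E\),
  so \(s_d=\sigma_d\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{many}]
  Define \(\Psi_d\colon S\Mat_d(D)\to SA_d\) by concatenation:
  \begin{equation*}
    \Psi_d(f)(r)=\psi_{d,i}\bigl(f(N_dr-i+1)\bigr)
    \quad\text{for }\frac{i-1}{N_d}\leq r\leq\frac{i}{N_d},
  \end{equation*}
  where \(f(0)=f(1)=0\).
  Homomorphisms are contractive and \(S\) commutes with \(c_0\)-sums,
  so these maps assemble into a homomorphism
  \(\Psi\colon S\bigoplus_d\Mat_d(D)\to SA\).
  Take \(s\) as in Lemma~\ref{corner}.
  By the assumption and~\eqref{e:cone}, we have \(\Phi_{j-1}(CA)=0\).
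  Hence there is \(x\in\Phi_j(A)\) with \(\partial x=\Psi_*\partial s\).

  The homomorphism \(\Psi_d\) is an orthogonal sum of \(N_d\) homomorphisms,
  the \(i\)th of which is homotopic to \(S\psi_{d,i}\).
  By Lemma~\ref{matricial} applied to \(SB_d\), we get
  \begin{equation*}
    \partial x_d
    =(\Psi_d)_*\partial\sigma_d
    =\sum_i(S\psi_{d,i})_*\partial\sigma_d
    =\partial\sum_i(\psi_{d,i})_*\sigma_d
    \quad\text{in }\Phi_{j-1}(SB_d).
  \end{equation*}
  By the same lemma, \(\partial\) is injective on \(\Phi_j(B_d)\).
\end{proof}

\section{Even degrees}\label{s:even}

The following is part~\eqref{i:even} of Theorem~\ref{examples}:

\begin{theorem}\label{even}
  Let \(A=\bigoplus_d\Mat_d\).
  Then \(K_{j-2}(CA)\neq0\) for every even \(j\leq-2\).
\end{theorem}

\begin{proof}
  We identify \(\Phi_j(\Mat_d)\) with \(\Phi_j(\CC)=\ZZ\)
  through the corner inclusion.
  Enumerate the family of Proposition~\ref{few} as \((U_n,u_n)_{n\geq1}\).

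  Fix \(n\) and~\(d\).
  The space \(Y\) of homomorphisms \(U_n\to\Mat_d\),
  with the topology of pointwise convergence, is compact Hausdorff.
  The evaluation map \(U_n\to\sC(Y;\Mat_d)\) sends \(u_n\) to a class in
  \(\Phi_j(\sC(Y;\Mat_d))\simeq\Phi_j(\sC(Y))\),
  whose value at \(\phi\in Y\) is \(\phi_*u_n\).
  By Lemma~\ref{local} and compactness, the set
  \begin{equation*}
    F_{n,d}=\{\phi_*u_n\mid\phi\colon U_n\to\Mat_d\}\subset\ZZ
  \end{equation*}
  is finite.

  Choose positive integers \(N_d\notin F_{1,d}\cup\dotsb\cup F_{d,d}\).
  Suppose that \(K_{j-2}(CA)=0\).
  We apply Proposition~\ref{many} with \(D=\CC\), \(\sigma=1\),
  \(A_d=B_d=\Mat_d\), and \(\psi_{d,i}=\id\).
  It gives \(x\in\Phi_j(A)\) with \(x_d=N_d\) for all~\(d\).
  By Proposition~\ref{few},
  there is \(n\) such that \(N_d\in F_{n,d}\) for all large~\(d\).
  This contradicts the choice of~\(N_d\).
\end{proof}

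\section{Odd degrees}\label{s:odd}

Let the circle group~\(\TT\) act diagonally by rotation on
\(X_N=(\CC\cup\{\infty\})^N\).
The fixed set is \(F_N=\{0,\infty\}^N\),
and the action on its complement is free.
We write \(o=(0,\dotsc,0)\) and let \(g\colon F_N\to\ZZ\)
count the coordinates equal to~\(\infty\).
Thus \(g\) vanishes only at~\(o\).

\begin{definition}\label{ad}
  For \(d\geq1\), put \(N_d=d^3\) and
  \(w_d(\lambda)=\diag(1,\lambda,\dotsc,\lambda^{d-1})\) for \(\lambda\in\TT\).
  Let \(B_d\) be the C*-algebra of continuous functions
  \(X_{N_d}\to\Mat_d\) vanishing on \(F_{N_d}\).
  Let \(A_d\subset B_d\) consist of those \(f\) satisfying
  \begin{equation*}
    f(\lambda z)=w_d(\lambda)f(z)w_d(\lambda)^{-1}
    \quad\text{for all }\lambda\in\TT\text{ and }z\in X_{N_d}.
  \end{equation*}
\end{definition}

In other words, the \((a,b)\) entry of \(f\in A_d\)
is equivariant of weight \(a-b\).
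The following is part~\eqref{i:odd} of Theorem~\ref{examples}:

\begin{theorem}\label{odd}
  Let \(A=\bigoplus_dA_d\).
  Then \(K_{j-2}(CA)\neq0\) for every odd \(j\leq-3\).
\end{theorem}

We need two lemmas.
The first is a Borsuk--Ulam theorem;
its proof is an instance of the localization formula~\cite{AtiyahBott84}.

\begin{lemma}\label{bu}
  Let \(V\) be a complex representation of~\(\TT\) of dimension \(k<N\)
  with no nonzero fixed vector.
  Let \(\nu\colon X_N\to V\) be continuous and equivariant,
  and put \(Z=\nu^{-1}(0)\), so that \(F_N\subset Z\).
  Then no clopen subset of~\(Z\) meets \(F_N\) exactly in \(\{o\}\).
\end{lemma}

\begin{proof}
  Write \(X=X_N\), and let \(H_\TT^*\) be rational Borel cohomology,
  with \(H^*_\TT(\mathrm{pt})=\QQ[c]\).
  Suppose that \(Z\) is the disjoint union of closed sets \(Z_0\) and~\(Z_1\)
  with \(Z_0\cap F_N=\{o\}\).
  Both sets are invariant since \(\TT\) is connected.
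  Pull back the Thom class of~\(V\) along~\(\nu\) to a class
  \((\tau_0,\tau_1)\) in
  \begin{equation*}
    H^{2k}_\TT(X,X\setminus Z)
    \simeq
    H^{2k}_\TT(X,X\setminus Z_0)\oplus H^{2k}_\TT(X,X\setminus Z_1).
  \end{equation*}
  Let \(a\in H^{2k}_\TT(X)\) be the image of~\(\tau_0\).
  Then \(a|_p=0\) for \(p\in F_N\setminus\{o\}\).
  Since \(o\notin Z_1\), the restriction \(a|_o\) is the Euler class of~\(V\).
  This is \(c^k\) times the product of the weights, so it is nonzero.
  Therefore
  \begin{equation}\label{e:alt}
    \sum_{p\in F_N}(-1)^{g(p)}a|_p\neq0.
  \end{equation}

  On the other hand, by Leray--Hirsch,
  \(H^*_\TT(X)\) is free over \(\QQ[c]\) on the products
  \(y_J=\prod_{i\in J}y_i\) for \(J\subset\{1,\dotsc,N\}\),
  where \(y_i\) is a class of degree~\(2\) pulled back from the \(i\)th factor.
  The class \(a\) involves only those \(y_J\) with \(\lvert J\rvert\leq k<N\).
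  For such~\(J\), the restriction \(y_J|_p\) is independent of
  some coordinate of~\(p\), so its alternating sum over \(F_N\) vanishes.
  This contradicts~\eqref{e:alt}.
\end{proof}

\begin{lemma}\label{small}
  Let \(U\) be a C*-algebra generated by \(t_1,\dotsc,t_m\),
  and let \(u\in\Phi_j(U)\) with \(j<0\).
  There is \(\epsilon>0\) such that \(\chi_*u=0\)
  for every homomorphism \(\chi\colon U\to\sC_0(Y)\)
  satisfying \(\lVert\chi(t_l)\rVert\leq\epsilon\) for all~\(l\).
\end{lemma}

\begin{proof}
  The homomorphisms \(U\to\CC\), including the zero map,
  form a compact subset \(P\subset\CC^m\).
  The image of \(u\) in \(\Phi_j(\sC(P))\) has value zero at \(0\in P\).
  By Lemma~\ref{local}, it vanishes on the intersection \(P_\epsilon\)
  of \(P\) with the closed polydisk of some radius \(\epsilon>0\).
  For \(\chi\) as in the statement,
  the composite \(U\to\sC_0(Y)\to\sC(Y^+)\) factors through \(\sC(P_\epsilon)\).
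  It remains to note that
  \(\Phi_j(\sC_0(Y))\to\Phi_j(\sC(Y^+))\) is split injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
  As \(j+1\) is even and negative,
  \(\Phi_{j+1}(\sC(F))=\ZZ^F\) for any finite set~\(F\).
  Let \(D=\sC_0((0,\infty))\),
  and let \(\sigma\in\Phi_j(D)\) be the boundary of
  the indicator function of~\(\infty\) for the extension
  \begin{equation*}
    0\to D\to\sC([0,\infty])\to\sC(\{0,\infty\})\to0.
  \end{equation*}
  For \(1\leq i\leq N_d\), define \(\psi_{d,i}\colon\Mat_d(D)\to A_d\) by
  \begin{equation*}
    \psi_{d,i}(f)(z)
    =w_d(z_i/\lvert z_i\rvert)\,f(\lvert z_i\rvert)\,
     w_d(z_i/\lvert z_i\rvert)^{-1},
  \end{equation*}
  interpreted as zero when \(z_i\in\{0,\infty\}\).

  We compute the resulting classes.
  Write \(X=X_{N_d}\) and \(F=F_{N_d}\).
  For a closed set \(Z\) with \(F\subset Z\subset X\), let
  \begin{equation*}
    \partial_Z\colon\ZZ^F=\Phi_{j+1}(\sC(F))\to\Phi_j(\sC_0(Z\setminus F))
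  \end{equation*}
  be the boundary map.
  On the upper left corner,
  \(\psi_{d,i}\) is the pullback along \(z\mapsto\lvert z_i\rvert\).
  So under \(\Phi_j(B_d)\simeq\Phi_j(\sC_0(X\setminus F))\),
  the class \((\psi_{d,i})_*\sigma_d\) is the image under~\(\partial_X\)
  of the indicator function of \(\{p\in F\mid p_i=\infty\}\).
  The sum of these classes is \(\partial_Xg\).

  Now suppose that \(K_{j-2}(CA)=0\).
  Proposition~\ref{many} gives \(x\in\Phi_j(A)\)
  such that \(x_d\) maps to \(\partial_Xg\) for every~\(d\).
  Choose \((U,u)\) and \(\phi_d\) for \(x\) by Proposition~\ref{few}.
  Let \(t_1,\dotsc,t_m\) be the generators of~\(U\),
  and take \(\epsilon\) from Lemma~\ref{small}.
  Fix \(d>m\) so large that \(x_d=(\phi_d)_*u\)
  and \(\lVert\phi_d(t_l)\rVert\leq\epsilon\) for all~\(l\).

  The off-diagonal entries of \(\phi_d(t_1),\dotsc,\phi_d(t_m)\)
  form an equivariant map \(\nu\colon X\to V\),
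  where all weights of~\(V\) are nonzero and
  \(\dim V=md(d-1)<N_d\).
  Put \(Z=\nu^{-1}(0)\).
  Over~\(Z\), the homomorphism \(\phi_d\) takes values in diagonal matrices.
  Its diagonal entries are homomorphisms \(U\to\sC_0(Z\setminus F)\),
  and each of them kills~\(u\) by Lemma~\ref{small}.
  By additivity, \(x_d\) restricts to zero over~\(Z\);
  i.e., \(\partial_Zg=0\).

  Hence \(g\) lifts to \(\Phi_{j+1}(\sC(Z))\).
  By Lemma~\ref{local}, the values of a lift form
  a locally constant function \(Z\to\ZZ\) extending~\(g\).
  Its zero set is clopen in~\(Z\) and meets \(F\) exactly in \(\{o\}\).
  This contradicts Lemma~\ref{bu}.
\end{proof}

\section{\texorpdfstring{\(K_{-2}\)}{K-2} of von Neumann algebras}\label{s:vn}

Let \(M\) be a von Neumann algebra.
Put \(\sM=M\mathbin{\bar\otimes}B(\ell^2)\)
and \(p_n=1\otimes(e_{11}+\dotsb+e_{nn})\).
For \(a\in\sM\), let \(s(a)\) be the projection onto \((\ker a)^\perp\).
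We consider
\begin{equation*}
  I=\{a\in\sM\mid s(a)\precsim p_n\text{ for some }n\},
\end{equation*}
where \(\precsim\) is Murray--von Neumann subequivalence.
We have \(s(ba)\leq s(a)\), \(s(a^*)\sim s(a)\),
and \(s(a+b)\leq s(a)\vee s(b)\).
Moreover, \((q\vee q')-q\precsim q'\) for projections \(q\) and~\(q'\).
It follows that \(I\) is a two-sided ideal,
not closed in general,
whose projections are stable under finite joins.

\begin{lemma}\label{morita}
  The inclusion \(M=p_1\sM p_1\subset I\) induces an equivalence on~\(K\).
  Also, \(K(\sM)=0\).
\end{lemma}

\begin{proof}
  The ideal \(I\) is the directed union of the rings \(q\sM q\)
  for projections \(q\in I\) with \(q\geq p_1\).
  If \(v^*v=q\) and \(vv^*\leq p_n\),
  then \(q=\sum_{i\leq n}(v^*e_{i1})p_1(e_{1i}v)\).
  So \(p_1\) is a full idempotent of \(q\sM q\),
  and the first claim follows from Morita invariance.

  The second claim is the swindle of~\cite{Wagoner72}.
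  Choose isometries \(v_0,v_1,\dotsc\in\sM\) with \(\sum_iv_iv_i^*=1\).
  Put \(\alpha(a)=\sum_iv_iav_i^*\) and \(t=\sum_iv_{i+1}v_i^*\),
  with strongly convergent sums.
  Then \(\alpha(a)=v_0av_0^*+t\alpha(a)t^*\),
  so \(\alpha_*=\id+\alpha_*\) on \(K_*(\sM)\).
\end{proof}

\begin{lemma}\label{coherent}
  The ring \(R=\sM/I\) satisfies \(K_{-1}(R)=0\).
\end{lemma}

\begin{proof}
  Let \(a,b\in\sM\).
  The operators \(ab\) and \(s(a)b\) have the same kernel,
  so \(ab\in I\) if and only if \(s(a)b\in I\).
  Hence the kernel of left multiplication by~\(a\) on~\(R\)
  is the direct summand \((1-s(a))R\).
  As right modules, \(\sM^2\simeq\sM\) and thus \(R^2\simeq R\).
  Therefore the kernel of any map
  between finitely generated free right \(R\)-modules is a direct summand.

  Consequently, the finitely presented right \(R\)-modules
  form an abelian category,
  and each of them has a resolution of length at most one
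  by finitely generated projective modules.
  The bounded derived category of this abelian category
  is thus the category of perfect complexes over~\(R\).
  We conclude by Schlichting's theorem that \(K_{-1}\) of
  any small abelian category vanishes~\cite[Theorem~6]{Schlichting06}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vn}]
  In the exact sequence
  \(K_{-1}(\sM/I)\to K_{-2}(I)\to K_{-2}(\sM)\),
  the outer terms vanish and the middle term is \(K_{-2}(M)\),
  by Lemmas~\ref{morita} and~\ref{coherent}.
\end{proof}

\section{Degree \texorpdfstring{\(-3\)}{-3}}\label{s:three}

Let \(Q=\Mat_2\otimes\Mat_2\otimes\dotsb\) be the CAR algebra.
In this section we identify \(\TT\) with \(\RR/\ZZ\),
so that \(SB\) is the kernel of the split surjection
\(\sC(\TT;B)\to B\) given by evaluation at~\(0\).
Our goal is the following:

\begin{theorem}\label{loop}
  The image of \(K_{-3}(SQ)\to K^{\tp}_{-3}(SQ)\) contains
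  the image of the map \(K^{\tp}_{-3}(S\CC)\to K^{\tp}_{-3}(SQ)\)
  induced by the unit.
\end{theorem}

Granting this, we finish the proofs of the first two theorems:

\begin{proof}[Proof of Theorem~\ref{examples}]
  Parts~\eqref{i:even} and~\eqref{i:odd}
  are Theorems~\ref{even} and~\ref{odd}.
  Let \(A\) be as in part~\eqref{i:three}, and suppose that \(K_{-3}(CA)=0\).
  Then the boundary map \(K_{-2}(A)\to K_{-3}(SA)\) is surjective.
  The boundary map \(K^{\tp}_{-2}(A)\to K^{\tp}_{-3}(SA)\) is bijective.
  So by Theorem~\ref{loop},
  the image of \(K_{-2}(A)\to K^{\tp}_{-2}(A)\simeq K_0(A)\)
  contains the class~\([1]\) of the unit.

  Let \(M\) be the von Neumann algebra generated by~\(A\)
  in the GNS representation of a tracial state.
  Then \(M\) has a tracial state, so \([1]\neq0\) in \(K_0(M)\).
  By naturality, this class comes from \(K_{-2}(M)\),
  which contradicts Theorem~\ref{vn}.
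\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Let \(A\) be the unitization of
  \(Q\oplus\bigoplus_d\Mat_d\oplus\bigoplus_dA_d\).
  It is separable and nuclear.
  By split exactness, \(K_j(CA)\) contains
  the corresponding groups of the three summands.
  For each \(j\leq-3\), one of these is nonzero by Theorem~\ref{examples}.
\end{proof}

To prove Theorem~\ref{loop},
we first realize the generator of \(K_{-3}(S\sK)\)
on a telescope whose matrix entries have rapidly shrinking supports.
We then let these supports rotate around the circle inside~\(Q\).

\begin{definition}
  Let \(\tilde T\) be the C*-algebra of continuous functions
  \(f\colon[0,1]\to\sK\) whose entry \(f_{ab}\)
  vanishes on \([2^{-\max(a,b)},1]\) for all \(a,b\geq1\).
  Let \(T\subset\tilde T\) be the ideal of functions with \(f(0)=0\).
  Thus \(T\subset S\sK\).
\end{definition}

\begin{lemma}\label{telescope}
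  The composite \(K_{-3}(T)\to K_{-3}(S\sK)\simeq K^{\tp}_{-3}(S\sK)\)
  is surjective.
\end{lemma}

\begin{proof}
  Evaluation \(\tilde T\to\sK\) at~\(0\) is surjective,
  since its image contains all finite matrices.
  The extension \(T\to\tilde T\to\sK\) maps to the extension
  \(S\sK\to\sC_0([0,1);\sK)\to\sK\).
  The middle term of the latter is stable and contractible,
  so its boundary map \(K_{-2}(\sK)\to K_{-3}(S\sK)\) is bijective.
  By naturality, this boundary map factors through \(K_{-3}(T)\).
\end{proof}

\begin{lemma}\label{rotate}
  There is a homomorphism \(\psi\colon T\to\sC(\TT;Q)\) that,
  under the stability isomorphism,
  induces the same map on \(K^{\tp}_*\) as the inclusion
  \(T\subset S\CC\otimes\sK\subset\sC(\TT;Q)\otimes\sK\).
\end{lemma}

\begin{proof}
  The diagonal subalgebra of~\(Q\) is \(\sC(\Omega)\),
  where \(\Omega\) is the space of binary sequences \((\omega_n)_{n\geq1}\).
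  Let \(\beta\in\sC(\Omega)\) be the function
  \(\beta(\omega)=\sum_n\omega_n2^{-n}\).
  Define a homomorphism
  \begin{equation*}
    \gamma\colon\sC(\TT)\to\sC(\TT;Q),
    \qquad
    \gamma(h)(r)=h(r+\beta).
  \end{equation*}
  Scaling \(\beta\) to zero shows that
  \(\gamma\) is homotopic to the inclusion \(h\mapsto h\otimes1\).

  For binary words \(w\) and \(w'\) of length~\(a\),
  let \(e_{w,w'}\in\Mat_2^{\otimes a}\subset Q\) be the matrix unit.
  Let \(w_a\) be the word \(1\dotsm10\) of length~\(a\), and put
  \begin{equation*}
    v_a=\sum_{w\in\{0,1\}^a}e_{w_a,w}.
  \end{equation*}
  No \(w_a\) is an initial segment of another,
  so \(v_a^*v_b=0\) for \(a\neq b\).
  We claim that, if \(h\) and \(h'\in\sC(\TT)\)
  vanish outside the arc \((0,2^{-a})\), then
  \begin{equation}\label{e:iso}
    \gamma(h)\,v_a^*v_a\,\gamma(h')=\gamma(hh').
  \end{equation}
  Indeed, \(v_a^*v_a=1+\sum_{w\neq w'}e_{w,w'}\).
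  The element \(\gamma(h)(r)\,e_{w,w'}\,\gamma(h')(r)\) is
  the tensor product of \(e_{w,w'}\) with the function
  \begin{equation*}
    \omega\mapsto h(r+\beta(w\omega))\,h'(r+\beta(w'\omega)).
  \end{equation*}
  For \(w\neq w'\), the two arguments differ by
  a multiple of \(2^{-a}\) that is nonzero in \(\RR/\ZZ\).
  They cannot both lie in the arc, so this function vanishes.
  This proves~\eqref{e:iso}.

  Let \(\sK'\supset\sK\) be the compact operators
  on the Hilbert space with one additional basis vector, indexed by~\(0\).
  For \(0\leq\theta\leq\pi/2\) and \(a\geq1\), put
  \begin{equation*}
    V_a(\theta)=\cos\theta\;v_a\otimes e_{00}+\sin\theta\;1\otimes e_{a0}
    \in Q\otimes\sK'.
  \end{equation*}
  Then \(V_a(\theta)^*V_b(\theta)\) is zero for \(a\neq b\),
  and is \((\cos^2\theta\;v_a^*v_a+\sin^2\theta)\otimes e_{00}\) for \(a=b\).
  Let \(T_n\subset T\) be the C*-subalgebra of \(\Mat_n\)-valued functions.
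  For \(f\in T_n\), define
  \begin{equation*}
    \psi_\theta(f)
    =\sum_{a,b\leq n}V_a(\theta)\,(\gamma(f_{ab})\otimes e_{00})\,V_b(\theta)^*
    \in\sC(\TT;Q)\otimes\sK'.
  \end{equation*}
  The entries in the \(b\)th row and column of any element of~\(T\)
  vanish outside \((0,2^{-b})\).
  So \eqref{e:iso} shows that \(\psi_\theta\) is a homomorphism on~\(T_n\),
  hence contractive.
  The union of the \(T_n\) is dense in~\(T\).
  Therefore the \(\psi_\theta\) extend to
  a homotopy of homomorphisms defined on~\(T\).

  The homomorphism \(\psi_0\) takes values in the corner
  \(\sC(\TT;Q)\otimes e_{00}\), and we call it~\(\psi\).
  The homomorphism \(\psi_{\pi/2}\) is the restriction of \(\gamma\otimes\id\),
  which is homotopic to the inclusion in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loop}]
  By Lemmas~\ref{telescope} and~\ref{rotate}, the image of
  \begin{equation*}
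    K_{-3}(T)\xrightarrow{\psi_*}K_{-3}(\sC(\TT;Q))
    \to K^{\tp}_{-3}(\sC(\TT;Q))
  \end{equation*}
  is the image of \(K^{\tp}_{-3}(S\CC)\).
  Now project to the summand corresponding to \(SQ\)
  in the split extension \(SQ\to\sC(\TT;Q)\to Q\).
\end{proof}

\section{Commutative Banach algebras}\label{s:ban}

Fix \(n\geq2\) and consider the graded ring
\begin{equation*}
  R=\CC[z_0,\dotsc,z_{n+1}]/(z_0^{n+3}+\dotsb+z_{n+1}^{n+3})
  =\bigoplus_{t\geq0}R_t.
\end{equation*}
Let \(\hat R=\prod_tR_t\) be its completion at the origin.

\begin{lemma}\label{cone}
  The group \(K_{-n}(R)\) is nonzero
  and maps isomorphically to \(K_{-n}(\hat R)\).
\end{lemma}

\begin{proof}
  The ring \(R\) is the homogeneous coordinate ring of
  a smooth projective variety~\(X\) of dimension~\(n\).
  For any such ring,
  Corti\~nas--Haesemeyer--Walker--Weibel~\cite[Theorem~2.1]{CHWW13} prove that
  \begin{equation*}
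    K_{-n}(R)\simeq\bigoplus_{t\geq1}H^n(X,\mathscr{O}_X(t)).
  \end{equation*}
  In our case \(\mathscr{O}_X(1)\) is the canonical bundle,
  so the summand \(t=1\) is nonzero.

  The punctured spectra of \(R\) and \(\hat R\) are regular and noetherian,
  so their negative \(K\)-groups vanish.
  Since \(n\geq2\), the localization sequence~\cite[Theorem~7.4]{TT90}
  identifies \(K_{-n}(R)\) and \(K_{-n}(\hat R)\)
  with the corresponding \(K\)-groups with support at the origin.
  These agree by excision~\cite[Proposition~3.19 and Theorem~7.1]{TT90}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{banach}]
  Let \(Z\) be the intersection of the cone defined by~\(R\)
  with the closed unit ball of \(\CC^{n+2}\).
  The restriction \(R\to\sC(Z)\) is injective;
  let \(E_n\) be the closure of its image.
  Taking the homogeneous part of degree~\(t\) is given by the formula
  \(f\mapsto\int_\TT\lambda^{-t}f(\lambda\,\cdot\,)\,d\lambda\),
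  so it is contractive.
  As \(R_t\) is finite-dimensional,
  it extends to a continuous map \(E_n\to R_t\).
  By density, these maps form a ring map \(E_n\to\hat R\)
  extending \(R\to\hat R\).
  Hence \(K_{-n}(E_n)\neq0\) by Lemma~\ref{cone}.

  The formula \(f\mapsto(r\mapsto f(r\,\cdot\,))\)
  defines a ring map \(E_n\to\sC([0,1];E_n)\).
  Its value at \(r=1\) is the identity,
  and its value at \(r=0\) factors through~\(\CC\).
  If \eqref{e:const} were surjective for \(E_n\) and \(j=-n\),
  the two evaluations would agree on \(K_{-n}\).
  The identity of \(K_{-n}(E_n)\) would then factor through
  \(K_{-n}(\CC)=0\), a contradiction.

  Finally, let \(A\) be the unitization of
  the \(c_0\)-sum of the \(E_n\) for \(n\geq2\).
  Each \(E_n\) is a retract of~\(A\) through continuous nonunital ring maps.
  So \eqref{e:const} is not surjective for~\(A\) in any degree \(\leq-2\).
\end{proof}

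\end{document}
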